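\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Cn}{\mathbb C^n}
\newcommand{\Pn}{\mathbb P^n}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Extremal functions off the hull]{Optimal regularity of plurisubharmonic extremal functions off the hull}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Siciak extremal function of a compact set in $\Cn$ with $C^{1,\alpha}$ boundary, $0<\alpha\le1$, is of class $C^{1,\alpha}$ outside the polynomial hull. Neither pseudoconvexity nor polynomial convexity is assumed. The same holds for the relative extremal function. The proof is a version of Krylov's weakly interior estimate in which the solution takes the place of the defining function.
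\end{abstract}

\maketitle

\section{Introduction}

In \cite{Si62} Siciak attached an extremal function to every compact set $K\subset\Cn$. Its plurisubharmonic form is
\[
V_K=\sup\{v\in\mathcal L\ |\ v\le0\text{ on }K\},
\]
where $\mathcal L$ consists of the plurisubharmonic functions on $\Cn$ with $v\le\log^+|z|+O(1)$. The zero set of $V_K$ is the polynomial hull $\widehat K$. When $V_K$ is continuous it solves $(dd^cV_K)^n=0$ outside $K$, see \cite{Kl}. For $n=1$ it is therefore harmonic off the hull. For $n\ge2$ the equation is degenerate and has no local regularity theory, so any smoothness has to be inherited from $K$.

Lempert \cite{Le} proved that $V_K$ is smooth outside a smoothly bounded strongly convex body. Beyond the convex case, the basic result is due to B. Guan.

\begin{theorem}[\cite{BG}]\label{bguan}
Let $K$ be the closure of a smoothly bounded strictly pseudoconvex domain, and suppose that $\widehat K=K$. Then $V_K$ is of class $C^{1,1}$ on the closure of $\Cn\setminus K$.
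\end{theorem}

Under the same hypotheses Gao, Ma, Yu and Zhang \cite{GMYZ} recently obtained the decay $|D^2V_K|\le C|z|^{-2}$.

In a bounded domain $\Om\supset K$ the role of $V_K$ is played by the relative extremal function, which we normalize as
\[
u_{K,\Om}=\sup\{v\in PSH(\Om)\ |\ v\le1,\ v\le0\text{ on }K\}.
\]
For strictly pseudoconvex $\Om$ its zero set is the holomorphic hull $\widehat K_\Om$. The next theorem is the analytic core of P. Guan's solution of a conjecture of Chern, Levine and Nirenberg. For earlier work see \cite{Mo}.

\begin{theorem}[\cite{PG02,PG10}]\label{pguan}
Let $\Om$ be a smoothly bounded strictly pseudoconvex domain. Let $K\subset\Om$ be the closure of another such domain, and suppose that $\widehat K_\Om=K$. Then $u_{K,\Om}\in C^{1,1}(\overline{\Om\setminus K})$.
\end{theorem}

In both theorems the convexity assumptions supply a smooth strictly plurisubharmonic subsolution, and the proofs depend on it. For a general $K$ the extremal function solves a free boundary problem instead. The hull is not known in advance, and it need not have smooth boundary even when $K$ does.

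The results available for general sets concern moduli of continuity, up to Lipschitz continuity, see \cite{Kl,DMN,Ng,Ah}. The $C^{1,1}$ theorems for envelopes \cite{Be09,To,CZ} do not apply either. They need an obstacle with second derivatives bounded from above, whereas $V_K$ is the envelope of an obstacle with a convex corner along $\partial K$. To our knowledge it has remained open whether $V_K$ must be $C^1$ off the hull, even for real analytic $\partial K$. We settle this question.

\begin{theorem}\label{main}
Let $0<\alpha\le1$ and let $K\subset\Cn$ be the closure of a nonempty bounded open set with $C^{1,\alpha}$ boundary. Then
\[
V_K\in C^{1,\alpha}_{loc}(\Cn\setminus\widehat K).
\]
If $\alpha=1$, or more generally if $K$ is a nonempty compact union of closed balls of one fixed radius, then $V_K\in C^{1,1}_{loc}(\Cn\setminus\widehat K)$ and
\begin{equation}\label{mainest}
\min\{V_K,1\}^2\,|D^2V_K|\le C\quad\text{a.e. in }\Cn\setminus\widehat K.
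\end{equation}
\end{theorem}

\begin{theorem}\label{mainrel}
Let $\Om\subset\Cn$ be a smoothly bounded strictly pseudoconvex domain and let $K\subset\Om$ be as in Theorem \ref{main}. Then the conclusions of that theorem hold with $V_K$ replaced by $u_{K,\Om}$ and $\Cn\setminus\widehat K$ replaced by $\overline\Om\setminus\widehat K_\Om$.
\end{theorem}

The $C^{1,1}$ statements cover every finite union of closed balls, and the closed $r$-neighborhood of every compact set. For $n\ge2$ the exponent $\alpha$ cannot be raised. Real analytic boundaries give neither $C^2$ regularity nor second derivatives bounded up to the hull.

The method comes from Krylov's weakly interior estimates \cite{Kr90,Kr94}, as simplified by Ivochkina, Trudinger and Wang \cite{ITW} and carried over to the complex setting by Dinew and Sroka \cite{DS}. We take two ideas from \cite{DS}. The first is Krylov's maximum principle. One maximizes, over the point and over auxiliary vector variables, the quotient of a second derivative by a quadratic barrier. The barrier is chosen so that only tangential directions count at the boundary. The second idea is that the Monge-Amp\`ere operator, unlike other Hessian operators, allows nonlinear holomorphic changes of variables.

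The barrier in \cite{DS} is made from a strictly plurisubharmonic defining function, and we have none. We make it from the solution $u$ itself. This amounts to estimating the second derivatives of $u$ along the vector fields
\begin{equation}\label{fields}
u_{z_j}\partial_{z_i}-u_{z_i}\partial_{z_j},\qquad u\,\partial_{z_i}.
\end{equation}
They span all directions where $u>0$, and they are tangent to the level set where $u=0$. For a smooth solution the fields in the first group are also holomorphic in the null directions of $dd^cu$.

The proof has three parts. We first write the extremal function as an envelope, round off the corner of the obstacle, and apply the approximation of Berman \cite{Be19}. This part uses only standard tools. The second and main part is a bound along the fields (\ref{fields}) that is independent of the rounding. Here the norm we put on vectors was suggested by the weights in Skoda's division theorem \cite{Sk}. The test function also contains the exponential of the squared gradient, a device of Pogorelov that was used for the complex equation in \cite{CTW}. The bound is linear in the semiconcavity constant of the defining function of $K$, and in the third part we deduce the case $\alpha<1$ from this by interpolation.

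Section \ref{prelim} fixes the notation. Section \ref{initial} contains the reductions and the standard estimates. The weakly interior estimate is proved in Section \ref{weak}. In Section \ref{proofs} we derive Theorems \ref{main} and \ref{mainrel}, as well as regularity at infinity. The last section gives examples showing the limits of these results.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
Repeated indices are summed. We write $v_i=\partial v/\partial z_i$ and $\partial v=(v_1,\dots,v_n)$, while $Dv$ and $D^2v$ are the real gradient and Hessian. For a real function $v$ and $\xi\in\Cn$ we put
\[
Q_v(z,\xi)=\frac12\frac{d^2}{dt^2}\Big|_{t=0}v(z+t\xi)=v_{i\bar j}\xi_i\bar\xi_j+\Re(v_{ij}\xi_i\xi_j).
\]
If $v$ is subharmonic, an upper bound for $Q_v$ on unit vectors gives a bound for $|D^2v|$.

For a smooth strictly plurisubharmonic function $U$, let $(U^{i\bar j})$ be the inverse of its complex Hessian and set
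\[
F=\log\det(U_{i\bar j}),\qquad L=U^{i\bar j}\partial_i\partial_{\bar j},\qquad\tau=\sum_iU^{i\bar i},\qquad\|a\|^2=U^{i\bar j}a_i\bar a_j.
\]
The Euclidean norm is $|a|$. We have
\[
LU=n,\qquad LU_k=F_k,\qquad\|a\|^2\le\tau|a|^2.
\]

We shall use the Fubini-Study potential $\ell(z)=\frac12\log(1+|z|^2)$. Its first and second derivatives are bounded, and
\begin{equation}\label{fs}
(\ell_{i\bar j})\ge\tfrac12e^{-4\ell}I,\qquad\det(\ell_{i\bar j})=2^{-n}e^{-2(n+1)\ell}.
\end{equation}

\subsection{Envelopes}
The two main theorems are proved together. In the \emph{global case} we set $\Om=\Cn$, $\mathcal P=\mathcal L$ and $u=V_K$. Recall that for $v\in\mathcal L$ the function $v-\ell$ extends to a $dd^c\ell$-plurisubharmonic function on $\Pn$.

In the \emph{relative case} $\Om=\{\sigma<0\}$ is bounded, and $\sigma$ is a smooth defining function that is strictly plurisubharmonic on $\overline\Om$. We then set $\mathcal P=\{v\in PSH(\Om)\ |\ v\le1\}$ and $u=u_{K,\Om}$.

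In both cases the envelope of a function $\phi$ is
\[
P(\phi)=\sup\{v\in\mathcal P\ |\ v\le\phi\text{ in }\Om\}.
\]
Subtracting a positive constant preserves $\mathcal P$, so
\begin{equation}\label{contraction}
|P(\phi)-P(\tilde\phi)|\le\sup|\phi-\tilde\phi|.
\end{equation}

\subsection{Differentiation along holomorphic vector fields}
We use the holomorphic invariance of the Monge-Amp\`ere operator in the following form.

\begin{proposition}\label{holo}
Let $U$ be smooth and strictly plurisubharmonic. Let $X$ be a holomorphic map into $\Cn$ with Jacobian matrix $X'$. Then
\[
L\big[Q_U(z,X(z))\big]\ge Q_F(z,X(z))-\Re\tr\big(X'(z)^2\big).
\]
\end{proposition}

\begin{proof}
For small real $t$ the function $w^t(z)=U(z+tX(z))$ satisfies, locally,
\[
\log\det(w^t_{i\bar j})=F(z+tX(z))+\log|\det(I+tX'(z))|^2.
\]
Differentiate twice at $t=0$. By the concavity of $\log\det$, the left hand side gives at most $2L[Q_U(z,X)]$. The right hand side gives $2Q_F(z,X)-2\Re\tr(X'^2)$.
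\end{proof}

\section{Initial adjustments}\label{initial}

From now on $K$ either has $C^{1,\alpha}$ boundary or is a union of closed balls of radius $r_0$. In both cases it contains a closed ball $B$, and hence $u\le\ell+C$. In the relative case we also fix a collar $N=\{z\in\overline\Om\ |\ \dist(z,\partial\Om)\le d_0\}$ disjoint from $K$.

\subsection{Basic reductions}
The first lemma is a classical one-variable barrier argument.

\begin{lemma}\label{lip}
We have $u\le C\dist(\cdot,K)$ near $K$.
\end{lemma}

\begin{proof}
Write $z\notin K$ as $z=b+t\nu$, where $b\in K$ is a nearest point and $|\nu|=1$. Put $a=\min\{\alpha,1/2\}$, or $a=1/2$ for a union of balls. There are $r,C_0>0$, independent of $z$, such that $b+\lambda\nu\in K$ for all $\lambda\in\mathbb C$ with $|\lambda|\le r$ and $\Re\lambda\le-C_0|\lambda|^{1+a}$. For small $r$ the region
\[
G=\{|\lambda|<r,\ \Re\lambda>-C_0|\lambda|^{1+a}\}
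\]
lies in the sector $|\arg\lambda|\le2\pi/3$.

Fix $\theta_0<\pi/2$ with $(1+a)\theta_0>\pi/2$ and let $h(\lambda)=\Re(\lambda-C_1\lambda^{1+a})$. If $C_1$ is large, then $h\ge|\lambda|^{1+a}$ on the part of $\overline G$ where $|\arg\lambda|\ge\theta_0$. After shrinking $r$, the same holds on the rest of $\overline G$.

Let $v\in\mathcal P$ with $v\le0$ on $K$. Then $v(b+\lambda\nu)\le Cr^{-1-a}h(\lambda)$ on $\partial G$, and hence in $G$. Taking $\lambda=t<r$ proves the lemma.
\end{proof}

\begin{definition}\label{adm}
Let $\Lambda,A\ge1$. A function $\rho\in C^\infty(\Cn)$ is called $(\Lambda,A)$-admissible if:
\begin{enumerate}
\item $|D\rho|\le\Lambda$, $|\rho-\ell|\le\Lambda$, and $\rho-\ell$ is constant outside a compact set;
\item $Q_\rho(z,\xi)\le A|\xi|^2$ for all $z$ and $\xi$;
\item in the relative case, $\rho\ge3$ on $N$ and $\rho\le1/8$ on $B$.
\end{enumerate}
\end{definition}

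We write $\rho^+=\max\{\rho,0\}$.

\begin{lemma}\label{obstacles}
There are constants $\Lambda,C$ and, for all small $\ep>0$, $(\Lambda,A_\ep)$-admissible functions $\rho_\ep$ such that:
\begin{enumerate}
\item if $\partial K\in C^{1,\alpha}$, then $A_\ep\le C\ep^{\alpha-1}$ and $|P(\rho_\ep^+)-u|\le C\ep^{1+\alpha}$;
\item if $K$ is a union of balls, then $A_\ep\le C$ and $|P(\rho_\ep^+)-u|\le C\ep$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case let $\psi$ be a $C^{1,\alpha}$ defining function with $K=\{\psi\le0\}$. In the second case put
\[
\psi(z)=\inf\{|z-c|^2-r_0^2\ |\ \overline B(c,r_0)\subset K\}.
\]
Then again $K=\{\psi\le0\}$, and $\psi-|z|^2$ is concave. In both cases $\dist(\cdot,K)\le C\psi^+$ near $K$.

By Lemma \ref{lip} we have $u\le C_1\psi^+$ on a neighborhood $W\Subset\Om$ of $K$, which we take disjoint from $N$. Choose $C_2\ge3$ with $u\le\ell+C_2$. Choose $\vartheta\in C_0^\infty(W)$ with $0\le\vartheta\le1$ and $\vartheta=1$ near $K$, and set
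\[
\rho_0=\vartheta C_1\psi+(1-\vartheta)(\ell+C_2).
\]
Then $u\le\rho_0^+$ in $\Om$ and $\rho_0^+=0$ on $K$. It follows that $u=P(\rho_0^+)$.

Define $\rho_\ep$ by the same formula, with $\psi$ replaced by its convolution with a radial mollifier at scale $\ep$. The assertions follow from the usual estimates for convolutions and from (\ref{contraction}).
\end{proof}

We now fix a $(\Lambda,A)$-admissible function $\rho$ and round off the corner of $\rho^+$. Let $\chi_1$ be a smooth convex function with $\chi_1(t)=1$ for $t\le0$ and $\chi_1(t)=t$ for $t\ge2$. For $0<\delta\le1/8$ put
\[
\chi(t)=\delta\chi_1(t/\delta),\qquad\phi=\chi\circ\rho.
\]
Then
\begin{equation}\label{chi}
\max\{\rho,\delta\}\le\phi\le\rho^++\delta,\qquad0\le\chi'\le1,\qquad0\le\chi''\le C/\delta,
\end{equation}
and $\chi''(\rho)=0$ wherever $\phi>2\delta$.

Following \cite{Be19}, for large $\beta$ we consider the equation
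\begin{equation}\label{berman}
\det(U_{i\bar j})=e^{\beta(U-\phi)}\det(\ell_{i\bar j})\quad\text{in }\Om.
\end{equation}
In the global case $\phi-\ell$ is smooth on $\Pn$. The Aubin-Yau theorem \cite{Au,Ya} then gives a strictly plurisubharmonic solution with $U-\ell\in C^\infty(\Pn)$.

In the relative case we use the theorem of \cite{CKNS}. It states that on a smoothly bounded strictly pseudoconvex domain the Dirichlet problem for $\det(U_{i\bar j})=f(z,U)$, with smooth data, $f>0$ and $f_U\ge0$, has a strictly plurisubharmonic solution in $C^\infty(\overline\Om)$. We take the solution of (\ref{berman}) with $U=1$ on $\partial\Om$.

In both cases (\ref{fs}) gives
\begin{equation}\label{F}
F=\beta(U-\phi)-2(n+1)\ell-n\log2.
\end{equation}

Until the end of Section \ref{weak} we distinguish two kinds of constants. Those denoted by $C,C_1,C_2,\dots$ depend only on $n,\Lambda,\Om,B$ and $N$. Those denoted by $C'$ may also depend on $\rho$ and $\delta$, but not on $\beta$. Estimates are asserted for $\beta\ge C'$, and $o(1)$ refers to $\beta\to\infty$ with $\rho$ and $\delta$ fixed.

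\subsection{Basic estimates}
The arguments here are of a standard kind, cf. \cite{Be19,CKNS}. We give them because the dependence of the constants matters.

Put $\underline u=\ell-\Lambda-1$ in the global case, and $\underline u=1+C\sigma$ with $C$ large in the relative case. Then
\[
\underline u\in\mathcal P,\qquad\underline u\le\phi-1,\qquad dd^c\underline u\ge dd^c\ell.
\]

\begin{proposition}\label{unif}
We have $\underline u\le U\le\phi+C'/\beta$, and $U\to P(\phi)$ uniformly as $\beta\to\infty$. In particular $|U-\ell|\le C$ and $U\ge\delta/2$.
\end{proposition}

\begin{proof}
In the global case the maxima below are taken on $\Pn$. At a positive maximum of $U-\phi$ we have $dd^cU\le dd^c\phi\le C'dd^c\ell$. Thus (\ref{berman}) gives $U\le\phi+C'/\beta$, and so $U\le P(\phi)+C'/\beta$.

Let $v\in\mathcal P$ with $v\le\phi$. Put $t=\beta^{-1/2}$ and $w=(1-t)v+t\underline u$, so that $w\le\phi-t$ and $dd^cw\ge t\,dd^c\ell$. Suppose that the upper semicontinuous function $w-U$ is positive somewhere. It then attains its maximum at an interior point, and there $dd^cU\ge t\,dd^c\ell$. At this point
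\[
t^n\le e^{\beta(U-\phi)}\le e^{\beta(w-\phi)}\le e^{-\beta t},
\]
which is false for large $\beta$. Hence $U\ge(1-t)P(\phi)+t\underline u$. It remains to note that $\max\{\underline u,\delta\}\le P(\phi)\le\underline u+C$.
\end{proof}

\begin{proposition}\label{grad}
We have $|DU|\le C$.
\end{proposition}

\begin{proof}
Let $e$ be a real unit vector. At an interior maximum of $U_e$ we have $0\ge LU_e=F_e$, so $U_e\le\phi_e+C/\beta\le C$ by (\ref{F}). In the global case $DU\to0$ at infinity, because $U-\ell$ is smooth on $\Pn$. In the relative case the inequalities $\underline u\le U\le1$ give $|DU|\le C$ on $\partial\Om$.
\end{proof}

\begin{proposition}\label{bdry}
In the relative case, $|D^2U|\le C$ on $\partial\Om$.
\end{proposition}

\begin{proof}
On $N$ we have $U-\phi\le-2$. Hence $\det(U_{i\bar j})\le e^{-2\beta}$ and $\tau\ge ne^{2\beta/n}\ge\beta$ there, and therefore $1+|DF|\le C\tau$ on $N$.

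The function $U$ is subharmonic, with $U\le1/2$ on $B$ and $U=1$ on $\partial\Om$. By the Hopf lemma, $DU=\lambda D\sigma$ on $\partial\Om$ with $1/C\le\lambda\le C$. Moreover $D^2U=\lambda D^2\sigma$ on the tangent spaces of $\partial\Om$.

Choose unitary coordinates centered at a boundary point, with $x_n$ along the inner normal. Let $t$ be one of the other real coordinates, and put $T=\partial_t-a\partial_{x_n}$ with $a=\sigma_t/\sigma_{x_n}$. Then
\[
L(TU)=TF-U_{x_n}La-2\Re\big(U^{i\bar j}a_iU_{x_n\bar j}\big).
\]
Since $U_{x_n}=2U_n+\sqrt{-1}\,U_{y_n}$ and $U^{i\bar j}U_{n\bar j}=\delta_{in}$, near the origin we get
\[
|L(TU)|\le C\tau+\|\partial U_{y_n}\|^2,\qquad L(U_{y_n}^2)\ge2\|\partial U_{y_n}\|^2-C\tau.
\]
On $\partial\Om$ we have $TU=0$ and $|U_{y_n}|\le C|z|$. Fix a small $r$ and take $1\ll C_1\ll C_2$. The functions
\[
w=\pm TU+U_{y_n}^2-C_1|z|^2+C_2\sigma
\]
satisfy $Lw\ge0$ in $\Om\cap\{|z|<r\}$, and $w\le0$ on the boundary of this set. As $w(0)=0$, we obtain $w_{x_n}(0)\le0$, and so $|U_{tx_n}(0)|\le C$.

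Finally, the block $(U_{i\bar j}(0))_{i,j<n}$ is at least $I/C$, the entries $U_{i\bar n}(0)$ with $i<n$ are bounded, and $\det(U_{i\bar j})\le1$. Thus $U_{n\bar n}(0)\le C$. This bounds $U_{x_nx_n}=4U_{n\bar n}-U_{y_ny_n}$ at the origin.
\end{proof}

\begin{proposition}\label{rough}
We have $|D^2U|\le C'$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{holo} with a constant unit vector $\xi$. At an interior maximum of $Q_U(\cdot,\xi)$ it gives $Q_F\le0$, so $Q_U\le Q_\phi+C/\beta\le C'$. In the global case $D^2U\to0$ at infinity. In the relative case we use Proposition \ref{bdry}.
\end{proof}

\section{Weak interior estimate}\label{weak}

The bound in Proposition \ref{rough} deteriorates as $\delta\to0$. In this section we use it only to control error terms, and we prove a bound that is uniform in $\delta$.

\subsection{Skew-symmetric tangential vector fields}
Let $S=(S_{ij})$ be a complex matrix with $S_{ij}=-S_{ji}$, and put $|S|^2=\sum_{i<j}|S_{ij}|^2$. For $a\in\Cn$ we have
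\begin{equation}\label{skew}
a_i(Sa)_i=0,\qquad|Sa|\le|S||a|.
\end{equation}
The inequality follows from $b_i(Sa)_i=\sum_{i<j}S_{ij}(b_ia_j-b_ja_i)$ and Lagrange's identity.

Fix a smooth nondecreasing function $\eta$ on $(0,\infty)$ such that $\eta(t)\le t$, $\eta(t)=t$ for $t\le1/2$, and $\eta$ is constant for $t\ge1$. Put
\[
p=\partial U,\qquad s=\eta(U),\qquad\gamma=2\log s.
\]
We estimate $Q_U$ on the vectors $Sp+s\zeta$, where $S$ and $\zeta\in\Cn$ are the auxiliary variables. The least value of $|S|^2+|\zeta|^2$ subject to $Sp+s\zeta=\xi$ is
\[
\frac{|\xi|^2+s^{-2}|U_i\xi_i|^2}{|p|^2+s^2}.
\]
This is our substitute for the barrier in \cite[Section 4]{DS}, although the formula itself will not be needed.

By Proposition \ref{grad} there is $R\le C$ with $|p|^2+s^2\le R^2$. Then (\ref{skew}) gives
\begin{equation}\label{R}
|Sp+s\zeta|\le R\quad\text{whenever }|S|^2+|\zeta|^2=1.
\end{equation}
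We have $L\gamma=2n(\log\eta)'(U)+2(\log\eta)''(U)\|p\|^2$, and the first term is nonnegative. So there is an absolute constant $c_0$ with
\begin{equation}\label{Lgamma}
L\gamma\ge-c_0\frac{\|p\|^2}{s^2}\ \text{ on }\{U\le1\},\qquad L\gamma=0\ \text{ on }\{U>1\}.
\end{equation}
On $\{U\le1\}$ we have $\ell\le C$ by Proposition \ref{unif}. Hence (\ref{fs}) gives
\begin{equation}\label{tau}
\tau\le C_3L\ell\quad\text{on }\{U\le1\}.
\end{equation}
We set $\kappa=1+2c_0C_3$ and
\[
\Psi=|p|^2+\kappa(\ell-U).
\]
Then $|\Psi|\le C$, and direct differentiation gives
\begin{equation}\label{LPsi}
L\Psi\ge\mathcal E+\kappa L\ell-C(1+|DF|),\qquad\mathcal E=\sum_k\big(\|\partial U_k\|^2+\|\partial U_{\bar k}\|^2\big).
\end{equation}

\subsection{Application of the maximum principle}

\begin{theorem}\label{weakint}
For $\beta\ge C'$, all $z\in\overline\Om$, all skew-symmetric $S$ and all $\zeta\in\Cn$,
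\[
Q_U(z,Sp+s\zeta)\le CA\big(|S|^2+|\zeta|^2\big).
\]
In particular $\min\{U,1\}^2|D^2U|\le CA$. The constant $C$ is independent of $A$, $\delta$ and $\beta$.
\end{theorem}

\begin{proof}
The second claim follows from the first with $S=0$, since $s\ge\frac12\min\{U,1\}$ and $U$ is subharmonic. To prove the first, put
\[
M=\sup\big\{e^{\Psi(z)}Q_U(z,Sp(z)+s(z)\zeta)\ \big|\ z\in\overline\Om,\ |S|^2+|\zeta|^2=1\big\}.
\]
This number is positive, because $U$ is strictly plurisubharmonic. It is attained, since in the global case $D^2U\to0$ at infinity. Let $(z_0,S,\zeta)$ be a maximum point, and write
\[
\xi=Sp(z_0)+s(z_0)\zeta,\qquad\mu=Me^{-\Psi(z_0)}=Q_U(z_0,\xi).
\]
As $|\Psi|\le C$, it suffices to prove $\mu\le CA$. If $z_0\in\partial\Om$, this follows from Proposition \ref{bdry} and (\ref{R}). We may thus assume that $z_0$ is an interior point and that
\begin{equation}\label{large}
\mu\ge1,\qquad\mu^2\ge4c_0R^4.
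\end{equation}
By Propositions \ref{unif} and \ref{rough} we also have $\mu\le C'$ and $1/s\le C'$. By homogeneity, for all $z$, all skew-symmetric $\tilde S$ and all $\tilde\zeta$,
\begin{equation}\label{max}
Q_U\big(z,\tilde Sp(z)+s(z)\tilde\zeta\big)\le Me^{-\Psi(z)}\big(|\tilde S|^2+|\tilde\zeta|^2\big),
\end{equation}
with equality at $(z_0,S,\zeta)$.

\medskip
\textbf{Step 1. Variation of the auxiliary variables.}
We show that at $z_0$
\begin{equation}\label{key}
\frac{|\zeta|^2\|p\|^2}{s^2}\le\frac{4R^4}{\mu^2}\,\mathcal E+2\tau.
\end{equation}
Define $q\in\Cn$ by $q_i=U_{ik}\xi_k+U_{i\bar k}\bar\xi_k$. Then
\[
Q_U(z_0,\xi+h)=Q_U(z_0,\xi)+2\Re(q_ih_i)+O(|h|^2).
\]
Differentiating (\ref{max}) in $\tilde\zeta_i$ and in $\tilde S_{ij}$, $i<j$, at the point of equality, we get
\begin{equation}\label{first}
sq_i=\mu\bar\zeta_i,\qquad q_ip_j-q_jp_i=\mu\bar S_{ij}.
\end{equation}
In particular $q\ne0$. By skew-symmetry the second identity holds for all $i,j$. Multiply it by $\bar q_j$ and sum over $j$:
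\[
|q|^2p=(p_j\bar q_j)\,q-\mu\,\overline{Sq}.
\]
Take the norm $\|\cdot\|$ of both sides. By (\ref{skew}) we have $\|\overline{Sq}\|\le\sqrt\tau\,|q|$, so
\[
|q|\,\|p\|\le|p|\,\|q\|+\mu\sqrt\tau.
\]
The first identity in (\ref{first}) gives $|q|=\mu|\zeta|/s$. Also $q=\xi_k\partial U_k+\bar\xi_k\partial U_{\bar k}$, and therefore $\|q\|^2\le2R^2\mathcal E$. Dividing by $\mu$ and squaring yields (\ref{key}).

Combining (\ref{key}) with (\ref{Lgamma}), (\ref{tau}) and (\ref{large}), we find $|\zeta|^2L\gamma\ge-\mathcal E-2c_0C_3L\ell$. By (\ref{LPsi}) and the choice of $\kappa$,
\begin{equation}\label{step1}
L\Psi+|\zeta|^2L\gamma\ge L\ell-C(1+|DF|)\quad\text{at }z_0.
\end{equation}

\medskip
\textbf{Step 2. A holomorphic extension of $\xi$.}
Introduce the holomorphic affine functions
\[
\begin{gathered}
g(z)=\Psi_j(z_0)(z-z_0)_j,\qquad k(z)=\gamma_j(z_0)(z-z_0)_j,\\
\pi_i(z)=U_i(z_0)+U_{ij}(z_0)(z-z_0)_j,
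\end{gathered}
\]
and the holomorphic vector field
\[
X(z)=e^{g(z)}\big(S\pi(z)+e^{k(z)}s(z_0)\zeta\big).
\]
Then $X(z_0)=\xi$. Only derivatives of $U$ of order at most two enter $X$, so $|X'(z_0)|\le C'$. We can write
\[
X=(e^gS)\,p+s\,\frac{e^{g+k}Z}{s},\qquad\text{where }Z=s(z_0)\zeta+e^{-k}S(\pi-p).
\]
Therefore (\ref{max}) gives $Q_U(z,X(z))\le MH(z)$, with equality at $z_0$, for
\[
H=e^{-\Psi+2\Re g}\big(|S|^2+e^{-\gamma+2\Re k}|Z|^2\big).
\]
Applying $L$ at $z_0$ and using Proposition \ref{holo}, we obtain
\begin{equation}\label{step2}
Q_F(z_0,\xi)-C'\le M\,LH(z_0).
\end{equation}

\medskip
\textbf{Step 3. Computation of $LH$.}
Both exponents in $H$ have zero gradient at $z_0$, and $\Re g$, $\Re k$ are pluriharmonic. Since $Z(z_0)=s(z_0)\zeta$ and $|S|^2+|\zeta|^2=1$, at $z_0$ we have
\begin{equation}\label{LH}
M\,LH=\mu\big(-L\Psi-|\zeta|^2L\gamma+s^{-2}L|Z|^2\big).
\end{equation}
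The map $\pi-p$ vanishes at $z_0$ together with its first derivatives in the variables $z_i$. Hence at $z_0$
\[
\partial_iZ=0,\qquad\partial_{\bar j}Z=-S\,\partial_{\bar j}p,\qquad LZ=S(\partial\gamma-\partial F).
\]
In the last formula we used $U^{i\bar j}\gamma_iU_{l\bar j}=\gamma_l$ and $LU_l=F_l$. Since $U^{i\bar j}U_{l\bar j}U_{i\bar r}=U_{l\bar r}$, it follows that
\[
L|Z|^2=S_{ml}\bar S_{mr}U_{l\bar r}+2\Re\big(\bar Z_m\,LZ_m\big)\le C'(1+|DF|).
\]
The inverse matrix $(U^{i\bar j})$ has dropped out of this expression. This is where the choice of the fields (\ref{fields}) is used.

Now insert (\ref{LH}) and (\ref{step1}) into (\ref{step2}), and recall that $1\le\mu\le C'$. We get $L\ell+Q_F(z_0,\xi)\le C'(1+|DF|)$. In view of (\ref{F}) this means
\begin{equation}\label{step3}
L\ell+\beta\big(\mu-Q_\phi(z_0,\xi)\big)\le C'\big(1+\beta|D(U-\phi)|\big)\quad\text{at }z_0.
\end{equation}

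\medskip
\textbf{Step 4. The point $z_0$ is almost a contact point.}
Inequality (\ref{step3}) implies $L\ell(z_0)\le C'\beta$. On the other hand, (\ref{berman}) and the arithmetic-geometric mean inequality give $L\ell\ge ne^{\beta(\phi-U)/n}$. Hence
\[
(\phi-U)(z_0)\le C'\frac{\log\beta}{\beta}.
\]
In the relative case this shows that $z_0\notin N$. So in both cases $\Om$ contains the closed ball of radius $t=\beta^{-1/2}$ about $z_0$. On this ball $\phi-U\ge-C'/\beta$ and $|D^2(\phi-U)|\le C'$. Taylor's formula gives
\[
t\,|D(\phi-U)(z_0)|\le C'\Big(\frac{\log\beta}{\beta}+t^2\Big).
\]
Thus $D(U-\phi)(z_0)=o(1)$. Dividing (\ref{step3}) by $\beta$ and dropping the positive term $L\ell$, we conclude that
\begin{equation}\label{step4}
\mu\le Q_\phi(z_0,\xi)+o(1).
\end{equation}

\medskip
\textbf{Step 5. Estimation of $Q_\phi$.}
At $z_0$ we have
\[
Q_\phi(z_0,\xi)=\chi'(\rho)\,Q_\rho(z_0,\xi)+2\chi''(\rho)\big(\Re(\rho_i\xi_i)\big)^2.
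\]
The first term is at most $AR^2$. By Step 4, $p=\chi'(\rho)\partial\rho+o(1)$ at $z_0$. The identity in (\ref{skew}) therefore gives
\[
\rho_i\xi_i=s\,\rho_i\zeta_i+o(1).
\]
If $\chi''(\rho)\ne0$ at $z_0$, then $s\le U\le\phi+o(1)\le2\delta+o(1)$ there. By (\ref{chi}), the second term is thus at most $C\delta^{-1}(\Lambda\delta)^2+o(1)$. Now (\ref{step4}) gives
\[
\mu\le AR^2+C\delta+o(1)\le CA
\]
for $\beta\ge C'$, as required.
\end{proof}

\section{Regularity of the extremal functions}\label{proofs}

\subsection{Passage to the limit}

\begin{proposition}\label{envelope}
Let $\rho$ be $(\Lambda,A)$-admissible and let $w=P(\rho^+)$. Then $w$ is continuous on $\overline\Om$ and locally $C^{1,1}$ on $\{z\in\overline\Om\ |\ w(z)>0\}$. Almost everywhere on this set
\[
\min\{w,1\}^2|D^2w|\le CA,
\]
where $C$ depends only on $n,\Lambda,\Om,B$ and $N$.
\end{proposition}

\begin{proof}
By (\ref{contraction}) and (\ref{chi}) we have $|P(\phi)-w|\le\delta$. Let $\delta\to0$, choosing $\beta$ sufficiently large for each $\delta$. By Proposition \ref{unif} the corresponding solutions $U$ converge uniformly to $w$. Their gradients are uniformly bounded. By Theorem \ref{weakint} they eventually satisfy $|D^2U|\le CA/\min\{t,1\}^2$ on $\{w>t\}$, for each $t>0$. These bounds pass to the limit.
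\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{mainrel}]
Let $u_\ep=P(\rho_\ep^+)$, with $\rho_\ep$ from Lemma \ref{obstacles}. These functions converge uniformly to $u$, so $u$ is continuous on $\overline\Om$. The complement of the hull is the set $\{u>0\}$.

If $\alpha=1$, or if $K$ is a union of balls, then $A_\ep\le C$. Proposition \ref{envelope} holds for $u_\ep$ with a constant independent of $\ep$, and hence its conclusion holds for $u$. This gives the $C^{1,1}$ regularity and (\ref{mainest}).

Let $\alpha<1$ and fix $z_1\in\overline\Om$ with $u(z_1)>0$. On a neighborhood of $z_1$ in $\overline\Om$, for small $\ep$, we have
\[
|u_\ep-u|\le C\ep^{1+\alpha},\qquad|D^2u_\ep|\le C\ep^{\alpha-1},
\]
where $C$ now depends on $z_1$. Apply the interpolation inequality
\[
|Dv|\le C\big(\ep^{-1}\|v\|_{L^\infty}+\ep\|D^2v\|_{L^\infty}\big)
\]
to $v=u_\ep-u_{\ep/2}$. On a smaller neighborhood it gives $|Du_\ep-Du_{\ep/2}|\le C\ep^\alpha$. Summing over dyadic scales shows that $u$ is $C^1$ there, with $|Du-Du_\ep|\le C\ep^\alpha$. Consequently
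\[
|Du(z)-Du(z')|\le C\ep^\alpha+C\ep^{\alpha-1}|z-z'|
\]
for $z,z'$ near $z_1$. The choice $\ep=|z-z'|$ completes the proof.
\end{proof}

\subsection{Regularity at infinity}
The automorphism argument of Bedford and Taylor \cite{BT} carries the estimate across the hyperplane at infinity. In particular, the decay proved in \cite{GMYZ} needs no convexity assumption.

\begin{corollary}
Let $K$ be a nonempty compact union of closed balls of one fixed radius. Then $V_K-\ell$ extends to a locally $C^{1,1}$ function on $\Pn\setminus\widehat K$. Hence $|D^2V_K|\le C|z|^{-2}$ for large $|z|$, and the Robin function
\[
z\longmapsto\lim_{|\lambda|\to\infty}\big(V_K(\lambda z)-\log|\lambda|\big)
\]
is locally $C^{1,1}$ on $\Cn\setminus\{0\}$.
\end{corollary}

\begin{proof}
The function $\widetilde V(w_0,w')=\log|w_0|+V_K(w'/w_0)$ extends to a plurisubharmonic function on $\mathbb C^{n+1}$, and $\widetilde V-\log|w|$ is bounded off the origin. Choose $r$ with $\widehat K\subset\{|z|<r\}$. For a complex $(n+1)\times(n+1)$ matrix $T$ of small norm put
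\[
v(z)=\tfrac12\widetilde V\big((I+T)(1,z)\big)+\tfrac12\widetilde V\big((I-T)(1,z)\big)-C|T|^2.
\]
Then $v\in\mathcal L$. By Theorem \ref{main}, we have $v\le V_K$ near the sphere $|z|=r$ if $C$ is large. The function equal to $V_K$ inside this sphere and to $\max\{v,V_K\}$ outside belongs to $\mathcal L$ and vanishes on $K$. Hence $v\le V_K$ for $|z|>r$.

Given $w$ with $|w'|>r|w_0|>0$ and a small vector $h$, choose $T$ with $Tw=h$ and $|T|=|h|/|w|$. By homogeneity,
\[
\widetilde V(w+h)+\widetilde V(w-h)-2\widetilde V(w)\le2C|h|^2/|w|^2.
\]
So the distributional Hessian of $\widetilde V$ is locally bounded from above on the cone $\{|w'|>r|w_0|\}$. Being subharmonic, $\widetilde V$ is locally $C^{1,1}$ there.
\end{proof}

\section{Obstructions to further regularity}

If $K$ is the unit ball of a complex norm $m$, then $V_K=\log^+m$. Outside $K$ this function is exactly as regular as $\partial K$. So for $n\ge2$ the exponent $\alpha$ in Theorem \ref{main} is optimal. The polydisc shows that a Lipschitz boundary does not give $C^1$ regularity.

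Additional smoothness of $\partial K$ does not help. The first example is of a familiar kind, based on convex envelopes in logarithmic coordinates.

\begin{example}
In $\mathbb C^2$ let $K=\{m\le1\}$, where $m(z)=|z|\exp(2|z_1z_2|^2/|z|^4)$ and $m(0)=0$. The boundary of $K$ is real analytic. With $t=\log|z_1/z_2|$ we have
\[
\log m=\tfrac12\log|z_1z_2|+f(t),\qquad f(t)=\tfrac12\log(2\cosh t)+\tfrac12(\cosh t)^{-2}.
\]
Here $f'(t)=\big(\frac12-(\cosh t)^{-2}\big)\tanh t$. Let $t_0>0$ solve $\cosh^2t_0=2$. The convex envelope $\hat f$ of $f$ is constant on $[-t_0,t_0]$ and equals $f$ elsewhere.

The function $h=\frac12\log|z_1z_2|+\hat f(t)$ is plurisubharmonic and $h\le\log m$, so $h^+\le V_K$. Restricting to lines through the origin gives $V_K\le\log^+m$. The maximum principle on the annuli $\{z_1z_2=c,\ |t|\le t_0\}$ improves this to $V_K\le h^+$. Since $f''(t_0)>0$, the function $V_K=h^+$ is not $C^2$ off the hull.
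\end{example}

The second example shows that a weight is needed in (\ref{mainest}).

\begin{example}
Let $K\subset\mathbb C^2$ be the union of the closed balls of radius $1/2$ centered at the points $(e^{i\theta},e^{-i\theta}/2)$. It is a tube around a round circle of radius $\sqrt5/2$, so its boundary is real analytic. For $|c|=1$ put
\[
f_c(z)=z_2\big(c+\bar cz_1^2-7z_1\big).
\]
On the ball with $\theta=0$ write $z_1=1+a$. There $|a|\le1/2$ and $2|az_2|\le|a|^2+|z_2|^2\le\Re z_2$, so
\[
\Re f_c\le(2\Re c-7)\Re z_2+\tfrac{19}2|az_2|\le0.
\]
The rotations $(e^{i\theta}z_1,e^{-i\theta}z_2)$ permute the polynomials $f_c$. Hence $\Re f_c\le0$ on all of $K$.

Fix a small $\ep>0$. The function equal to $\max\{\ep\Re f_c,\log(|z|/2)\}$ for $|z|<4$ and to $\log(|z|/2)$ elsewhere belongs to $\mathcal L$ and is nonpositive on $K$. Therefore $V_K(0,z_2)\ge\ep|z_2|$ for small $z_2$. On the other hand $V_K(0)=0$, because $K$ contains the circle $\{(e^{i\theta},0)\}$.

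By symmetry $V_K(0,z_2)=\varphi(|z_2|)$ for some function $\varphi$, and $\varphi'(r)\ge\ep$ along a sequence $r\to0$. In every neighborhood of such a point $(0,r)$, the Lipschitz constant of $DV_K$ is at least
\[
\varphi'(r)/r\ge\ep^2/V_K(0,r).
\]
\end{example}

Thus the exponent $2$ in (\ref{mainest}) cannot be replaced by any number smaller than $1$. We do not know its best value in the interval $[1,2]$.

\begin{thebibliography}{GMYZ}

\bibitem[Ah]{Ah} H. Ahn, \emph{H\"older regularity of Siciak-Zaharjuta extremal functions on compact Hermitian manifolds}, arXiv:2604.01887.

\bibitem[Au]{Au} T. Aubin, \emph{\'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. 102 (1978), 63--95.

\bibitem[BT]{BT} E. Bedford, B. A. Taylor, \emph{The Dirichlet problem for a complex Monge-Amp\`ere equation}, Invent. Math. 37 (1976), 1--44.

\bibitem[Be09]{Be09} R. Berman, \emph{Bergman kernels for weighted polynomials and weighted equilibrium measures of $\mathbb C^n$}, Indiana Univ. Math. J. 58 (2009), 1921--1946.

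\bibitem[Be19]{Be19} R. Berman, \emph{From Monge-Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019), 365--394.

\bibitem[CKNS]{CKNS} L. Caffarelli, J. J. Kohn, L. Nirenberg, J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations. II}, Comm. Pure Appl. Math. 38 (1985), 209--252.

\bibitem[CTW]{CTW} J. Chu, V. Tosatti, B. Weinkove, \emph{On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics}, Ann. PDE 3 (2017), Paper No. 15.

\bibitem[CZ]{CZ} J. Chu, B. Zhou, \emph{Optimal regularity of plurisubharmonic envelopes on compact Hermitian manifolds}, Sci. China Math. 62 (2019), 371--380.

\bibitem[DS]{DS} S. Dinew, M. Sroka, \emph{A priori estimates for the complex Monge-Amp\`ere equation after Krylov}, arXiv preprint, July 2025.

\bibitem[DMN]{DMN} T.-C. Dinh, X. Ma, V.-A. Nguyen, \emph{Equidistribution speed for Fekete points associated with an ample line bundle}, arXiv:1505.08050.

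\bibitem[GMYZ]{GMYZ} Z. Gao, X.-N. Ma, B. Yu, D. Zhang, \emph{$C^{1,1}$ regularity global estimates for homogeneous complex Hessian equations on punctured domains}, arXiv:2609.14692.

\bibitem[BG]{BG} B. Guan, \emph{On the regularity of the pluricomplex Green functions}, Int. Math. Res. Not. (2007), Art. ID rnm106.

\bibitem[PG02]{PG02} P. Guan, \emph{The extremal function associated to intrinsic norms}, Ann. of Math. 156 (2002), 197--211.

\bibitem[PG10]{PG10} P. Guan, \emph{Remarks on the homogeneous complex Monge-Amp\`ere equation}, in: Complex Analysis, Trends Math., Birkh\"auser, 2010, 175--185.

\bibitem[ITW]{ITW} N. Ivochkina, N. Trudinger, X.-J. Wang, \emph{The Dirichlet problem for degenerate Hessian equations}, Comm. Partial Differential Equations 29 (2004), 219--235.

\bibitem[Kl]{Kl} M. Klimek, \emph{Pluripotential Theory}, Oxford University Press, 1991.

\bibitem[Kr90]{Kr90} N. V. Krylov, \emph{Smoothness of the payoff function for a controllable diffusion process in a domain}, Math. USSR-Izv. 34 (1990), 65--95.

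\bibitem[Kr94]{Kr94} N. V. Krylov, \emph{Weak interior second order derivative estimates for degenerate nonlinear elliptic equations}, Differential Integral Equations 7 (1994), 133--156.

\bibitem[Le]{Le} L. Lempert, \emph{Symmetries and other transformations of the complex Monge-Amp\`ere equation}, Duke Math. J. 52 (1985), 869--885.

\bibitem[Mo]{Mo} R. Moriy\'on, \emph{Regularity of the Dirichlet problem for the degenerate complex Monge-Amp\`ere equation}, Comm. Pure Appl. Math. 35 (1982), 1--27.

\bibitem[Ng]{Ng} N. C. Nguyen, \emph{Regularity of the Siciak-Zaharjuta extremal function on compact K\"ahler manifolds}, arXiv:2305.04171.

\bibitem[Si]{Si62} J. Siciak, \emph{On some extremal functions and their applications in the theory of analytic functions of several complex variables}, Trans. Amer. Math. Soc. 105 (1962), 322--357.

\bibitem[Sk]{Sk} H. Skoda, \emph{Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids}, Ann. Sci. \'Ecole Norm. Sup. 5 (1972), 545--579.

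\bibitem[To]{To} V. Tosatti, \emph{Regularity of envelopes in K\"ahler classes}, Math. Res. Lett. 25 (2018), 281--289.

\bibitem[Ya]{Ya} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation. I}, Comm. Pure Appl. Math. 31 (1978), 339--411.

\end{thebibliography}

\end{document}
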